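\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Asym}{\mbox{\textsc{Asym}}}
\newcommand{\Abs}{\mbox{\textsc{Abs}}}
\newcommand{\ALG}{\mathit{ALG}}
\newcommand{\OPT}{\mathit{OPT}}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}
\begin{titlepage}
\title{Online vector bin packing, up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
We study online bin packing of $d$-dimensional vectors. The published bounds on its best possible asymptotic competitive ratio are a lower bound of $\Omega(d/\log^2 d)$ and the upper bound of $d+0.7$, proved for First Fit in 1976.

We determine this ratio for deterministic algorithms up to an additive constant that does not depend on the dimension. For every $d\geq 3$, it is at least $\frac d2+\frac{14}{13}$ and at most $\frac d2+17$. The lower bound is an adaptive construction in which the order of the coordinates changes from phase to phase. The upper bound follows from a stronger guarantee in terms of volume: our algorithm uses at most $V/2+17\cdot \OPT+6\log_2 d$ bins, where $V$ is the sum of all components of all items. In particular, the best possible absolute competitive ratio is $\frac d2+O(\log d)$.
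\end{abstract}
\end{titlepage}

\section{Introduction}
We consider the vector packing problem (VP) in a fixed dimension $d\geq 2$. An item is a non-zero vector in $[0,1]^d$ with rational components. A set of items fits into a bin if its sum is at most $1$ in every coordinate, and the goal is to pack all items into as few bins as possible. An online algorithm must choose the bin of each item before it sees the next one, and it cannot change this choice. Algorithms are deterministic unless stated otherwise.

For an input $L$, let $\ALG(L)$ be the number of bins used by an algorithm $\ALG$, and let $\OPT(L)$ be the minimum number of bins. The absolute and the asymptotic competitive ratios of $\ALG$ are, respectively,
$$\sup_L \frac{\ALG(L)}{\OPT(L)} \qquad\mbox{and}\qquad \lim_{K\to\infty}\ \sup_{\OPT(L)\geq K}\frac{\ALG(L)}{\OPT(L)}\ .$$
Following \cite{BEL}, we write $\Abs(d)$ and $\Asym(d)$ for their infima over all online algorithms. Clearly $\Asym(d)\leq\Abs(d)$.

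Balogh, Epstein, and Levin \cite{BEL} proved that $\Asym(d)=\Omega(d/\log^2 d)$; see also the later version with Cohen \cite{BCEL}. Our main result is that for every $d\geq3$,
$$\frac d2+\frac{14}{13}\ \leq\ \Asym(d)\ \leq\ \frac d2+17\ .$$
In Section \ref{sec:phases} we present the main construction. It shows in particular that the ratio is exactly $\frac{d+1}2$ if every item has a component above $\frac12$. In Section \ref{sec:lower} we precede this construction with very small items and obtain the lower bound. It improves the bounds of \cite{BEL} for every $d\geq3$. For example, for $d=3$ the bound increases from $\frac94$ to $\frac{67}{26}\approx2.577$, and for $d=8$ it increases from $\frac{76}{29}\approx 2.62$ to $\frac{66}{13}\approx5.077$. In Section \ref{sec:upper} we give a polynomial time online algorithm satisfying
\begin{equation}\label{eq:volume}
\ALG(L)\ \leq\ \frac{V(L)}2+17\cdot\OPT(L)+6\log_2 d\ ,
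\end{equation}
where $V(L)\leq d\cdot\OPT(L)$ is the sum of all components of all items. This gives the upper bound, and it also shows that $\Abs(d)$ and $\Asym(d)$ differ by $O(\log d)$.

The additive constant is the main difficulty in the upper bound. Items with a component above $\frac12$ can be packed in pairs, and on the remaining items First Fit has ratio $O(\sqrt d)$ \cite{LP}. This simple combination yields only $\frac d2+O(\sqrt d)$, since an optimal solution may hide the second kind of items in the space left by the first kind. Our algorithm saves bins on big items in proportion to the space that they leave. It does so on all scales at once, and the costs of the scales form a geometric series.

Our lower bound builds on the construction of \cite{BEL} for medium sized dimensions, which gives $\Omega(\sqrt d)$. From there we take the use of phases, the adaptive tiny components that make the bins of earlier phases useless, and the roles of the first and the last phase. In that construction every phase consumes its own coordinates. In ours every phase uses the same coordinates, and a second adaptive value prevents the algorithm from placing more than two items of a phase in one bin. The offline solution is kept balanced by a quadratic potential, as in Blackwell's approachability theorem \cite{Bl} and in back-pressure scheduling \cite{TE}. The counting argument for the very small items is of the kind used in \cite{GKW,ACR}.

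We turn to other earlier work. Garey et al.\ \cite{GGJY} proved that First Fit has asymptotic ratio $d+0.7$. To our knowledge this is the best published upper bound for general $d$, and our bound is smaller for $d\geq33$. Azar et al.\ \cite{ACKS} obtained the first nearly linear lower bound, for the absolute ratio, from the online coloring bound of Halld\'orsson and Szegedy \cite{HS}. The idea of creating conflicts between a full coordinate and a tiny component appears in their work. Li and Pankratov \cite{LP} simplified this reduction, and analyzed First Fit for items with bounded components by double counting. Lemma \ref{lem:flat} below uses a related averaging argument. Bansal and Cohen \cite{BC} proved an asymptotic lower bound of $\Omega(d/\log^3 d)$ that also holds for randomized algorithms. For $d=2$, a lower bound slightly above $2$ is known \cite{BBDEL}. If all components are very small, the optimal ratio tends to $e$ as $d$ grows \cite{ACFR,ACR}.

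We do not determine the additive constant exactly, and we do not know whether $\Abs(d)-\frac d2$ is bounded. Our lower bound uses adaptivity in an essential way, so it does not apply to randomized algorithms against an oblivious adversary.

\section{Preliminaries: adaptive constructions}\label{sec:prelim}
We use a version of the adaptive method of \cite{BBDEL}. In Sections \ref{sec:prelim}--\ref{sec:lower}, fix an online algorithm $\ALG$ and a large integer $M$, and let
$$\Lambda=(4M+1)(4M+d)\ ,\qquad T=32M^2+16dM+1\ .$$

The adversary creates at most $T$ numbers, called {\em values}, one at a time. It may insert each new value at any position in the sorted list of the earlier ones. To do so, it uses numbers $\Lambda^{-k}$ and starts with two sentinels, of exponents $k=0$ and $k=2^T$. The exponent of a new value is the average of the exponents of its two neighbors. After $t$ insertions all exponents are multiples of $2^{T-t}$, so they remain distinct integers. Hence every value is at most $1/\Lambda$, and any two values differ by a factor of at least $\Lambda$.

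Each value is marked {\em low} or {\em high} before the next one is created, and all low values are smaller than all high values. The position between the low and the high values is called the {\em gap}. A value created in the gap may receive either mark. We will use two facts repeatedly.
\begin{itemize}
\item[(F1)] At the end, every low value is smaller than every high value.
\item[(F2)] A value created in the gap is smaller than all values that are high at that time.
\end{itemize}

An item is {\em large} if $\ALG$ packs it into a new bin, and {\em small} otherwise. Except for the items of the last part of the input, every item $x$ has a value $a(x)$, which is created in the gap just before $x$ is presented. Once $x$ is packed, $a(x)$ is marked high if $x$ is large and low if $x$ is small.

\section{The main construction}\label{sec:phases}
Let $1\leq n\leq d$ and $1\leq N\leq 4M$ be integers. We assume that a prefix $L_0$ of at most $32M^2$ items, possibly empty, has already been presented. We call it {\em suitable} if the following conditions hold.
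\begin{itemize}
\item The first $n$ components of every item $x$ of $L_0$ are equal to $a(x)$.
\item The small items of $L_0$ can be split into $2N$ groups, each of which has at most $4M$ items and fits into a bin.
\end{itemize}
We extend $L_0$ by $N$ phases and a last part. All new items are zero in the coordinates above $n$. Each of them has exactly one component above $\frac12$, whose index is called its {\em type}. Let $H=\{2,\ldots,n\}$ and $m=|H|=n-1$.

\paragraph{The items of a phase.}
Before each phase, the adversary chooses an ordering $j_1,\ldots,j_m$ of $H$, as explained below. Let $j_0=1$, and let $F_p=\{j_{p+1},\ldots,j_m\}$. Thus $F_0=H$ and $F_m=\emptyset$. The phase consists of steps $p=0,1,\ldots,m$. In step $p$, the adversary presents items $x$ whose components are
$$x_i=\begin{cases}1-b(x) & \mbox{if } i=j_p,\\ b(x) & \mbox{if } i\in F_p,\\ a(x) & \mbox{for all other } i\leq n,\end{cases}$$
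until one of them is packed into a new bin.

Here $b(x)$ is a second value. It is created just before $a(x)$ and is marked high at once, so $a(x)<b(x)$. For the first item of the phase, it is created in the gap. If $y$ immediately follows $x$ in the phase, then $b(y)$ is inserted immediately above $b(x)$ if $x$ is large, and immediately below $b(x)$ if $x$ is small. In both cases $b(y)$ exceeds all low values, so its mark is valid.

A value inserted next to $b(x)$ compares with every other existing value as $b(x)$ does. By induction along the phase, we obtain two more facts.
\begin{itemize}
\item[(F3)] For every item $y$ of a phase, $b(y)$ is smaller than all values that were high before the phase started.
\item[(F4)] If $y$ arrives at any time after $x$ in the same phase, then $b(y)>b(x)$ if $x$ is large, and $b(y)<b(x)$ if $x$ is small.
\end{itemize}

\paragraph{The last part of the input.}
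After the $N$ phases, the adversary creates a value $\beta$ in the gap and marks it high. It presents $N$ items whose first component is $1-\beta$ and whose other components are zero. The complete input is denoted by $L$.

\paragraph{Analyzing the packing of the algorithm.}
For a given phase, let $s_p$ be the number of small items in step $p$.

\begin{lemma}\label{lem:alg}
In every phase, $s_0=0$ and $s_1+\cdots+s_p\leq p$ for $1\leq p\leq m$. Moreover,
$$\ALG(L)=\ALG(L_0)+(n+1)N\ .$$
\end{lemma}
\begin{proof}
Consider a bin opened before some phase. Its first item $x$ is large, and each of the first $n$ components of $x$ is at least $a(x)$. By (F3), every item $y$ of the phase has $b(y)<a(x)$. Since $y$ has a component equal to $1-b(y)$, it does not fit into this bin. In particular, $s_0=0$.

Next, let $x$ be a small item of step $p$, and let $y$ be a later item of the same phase. If $y$ also belongs to step $p$, the two items have the same type and cannot share a bin. Otherwise, the type of $y$ is in $F_p$. In that coordinate their sum is $b(x)+1-b(y)$, which exceeds $1$ by (F4). Thus every bin receives at most one small item of the phase. The small items of steps $1,\ldots,p$ can use only the $p$ bins opened in steps $0,\ldots,p-1$, which proves the inequality.

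It follows that every step terminates, and that every phase opens exactly $n$ bins. By (F2), $\beta<a(x)$ for every large item $x$ that precedes the last part. Hence each item of the last part needs a new bin.
\end{proof}

A phase has fewer than $2d$ items, with two values each. Therefore the total number of values is indeed at most $T$.

\paragraph{Choosing the order of the types.}
The offline solution will use one bin for all large items of a phase. Our goal is to pack the small items of all phases into about $N$ further bins. A small item of step $p$ has a high value in the coordinates of $F_p$, so its bin should not receive items of these types in later phases.

To keep track of this, the adversary maintains a collection of {\em active} bins, each with a {\em label} $S\subseteq H$. The label is the set of types that the bin may no longer receive, and it can only grow. Let $r=\lceil 2n\sqrt N\rceil+n$. Initially there are $r$ empty active bins with each of the $2^m$ labels. At any time, let $r+z(S)$ be the number of active bins with label $S$. We view $z$ as a vector indexed by the subsets of $H$.

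Before a phase, we first make $z$ monotone. As long as there are sets $S\subset S'$ with $z(S)>z(S')$, we change the label of $z(S)-z(S')$ bins from $S$ to $S'$. This swaps two entries of $z$, so it preserves the Euclidean norm $\|z\|$. The process terminates because the total size of the labels increases.

We then choose the ordering backwards, starting from $F_m=\emptyset$. For $p=m,m-1,\ldots,1$, call a pair $(j,S)$ {\em admissible for $p$} if $j\in H$ and $F_p\subseteq S\subseteq H\setminus\{j\}$. Such pairs exist since $|F_p|<m$. Let $(j_p,S_p)$ be an admissible pair minimizing $z(S\cup\{j\})-z(S)$, let $g_p$ be this minimum, and set $F_{p-1}=F_p\cup\{j_p\}$.

When the phase is over, we update the active bins. Every small item of step $p$ is packed into an active bin with label $S_p$, whose label becomes $S_p\cup\{j_p\}$. In addition, one bin with label $H$ stops being active, and a new empty active bin with label $\emptyset$ is created. The bins chosen in this update are distinct, and they are chosen according to their labels at the start of the phase.

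\begin{lemma}\label{lem:stock}
The bins required for the update exist in each of the $N$ phases.
\end{lemma}
\begin{proof}
We show by induction that $\|z\|^2\leq4n^2q$ after $q\leq N$ phases. This bound implies that at least $r-2n\sqrt N\geq n$ active bins have any given label. That suffices for the next update, which chooses at most $m+1=n$ bins by Lemma \ref{lem:alg}.

Consider one phase, and let $z$ be the monotone vector at its start. A pair that is admissible for $p-1$ is also admissible for $p$. Hence $g_1\geq\cdots\geq g_m\geq0$. Setting $g_{m+1}=0$ and using Lemma \ref{lem:alg}, we get
$$\sum_{p=1}^m s_pg_p=\sum_{p=1}^m(g_p-g_{p+1})(s_1+\cdots+s_p)\leq\sum_{p=1}^m(g_p-g_{p+1})\,p=\sum_{p=1}^m g_p\ .$$
The pair $(j_p,F_p)$ is admissible for $p$, so $g_p\leq z(F_{p-1})-z(F_p)$. Summing over $p$ gives
$$\sum_{p=1}^m s_pg_p\leq z(H)-z(\emptyset)\ .$$
Writing $e_S$ for the unit vector of $S$, the update adds to $z$ the vector
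$$\Delta=e_\emptyset-e_H+\sum_{p=1}^m s_p\left(e_{S_p\cup\{j_p\}}-e_{S_p}\right).$$
We have just shown that $\langle z,\Delta\rangle\leq0$. Since $\|\Delta\|\leq2(m+1)=2n$, it follows that $\|z+\Delta\|^2\leq\|z\|^2+4n^2$.
\end{proof}

\paragraph{The offline packing.}
Suppose that the large items of $L_0$ can be packed into $Y$ bins.

\begin{lemma}\label{lem:opt}
We have $N\leq\OPT(L)\leq 2N+Y+2^{n+1}n\sqrt N$.
\end{lemma}
\begin{proof}
The first inequality holds because of the last part. For the second, we use $Y$ bins for the large items of $L_0$, one bin for the large items of each phase, and the $N+2^mr$ labeled bins, whether they are still active or not. Note that $2^mr\leq2^{n+1}n\sqrt N$. We choose $N$ labeled bins and add one item of the last part to each. Each of these $N$ bins, and each of the $N$ bins of the phases, also receives one group of small items of $L_0$.

We verify that the labeled bins and the bins of the phases are feasible. In the coordinates above $n$, only the group of $L_0$ contributes, and it fits by assumption. The items that follow $L_0$ have distinct types in each bin, so a bin has at most $4M+n\leq\Lambda$ items.

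Fix a bin and a coordinate $i\leq n$. If no item of the bin has type $i$, then all components in this coordinate are at most $1/\Lambda$, and we are done. Otherwise, a unique item $x$ has type $i$, and $x_i=1-b$ for a high value $b$. It suffices to show that every other item $y$ of the bin has $y_i<b$. Indeed, $y_i$ is zero or a value, so then $y_i\leq b/\Lambda$. If $y$ belongs to $L_0$, then $y_i$ is low and (F1) applies. Three cases remain.

First, let $x$ be a large item of a phase. If $y$ is an earlier large item of that phase, then $y_i=b(y)<b(x)$ by (F4). If it is a later one, then $y_i=a(y)<b(x)$ by (F2).

Second, let $x$ be a small item of a phase, so that $i\in H$. Suppose that $y$ belongs to step $p$ of an earlier phase. Since the time $y$ was packed, the label of the bin has contained the set $F_p$ of that phase. The label did not contain $i$ when $x$ was packed, so $i\notin F_p$. Thus $y_i=a(y)$, which is low. If $y$ belongs to a later phase, then $y_i\leq b(y)<b(x)$ by (F3). If $y$ belongs to the last part, then $y_i=0$.

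Third, let $x$ belong to the last part, so that $i=1$. Every small item $y$ of a phase belongs to a step $p\geq1$. Hence $y_1=a(y)$, which is low.
\end{proof}

We summarize the construction as follows.

\begin{theorem}\label{thm:phases}
Every suitable prefix $L_0$ whose large items fit into $Y$ bins can be extended to an input $L$ such that
$$\ALG(L)=\ALG(L_0)+(n+1)N\qquad\mbox{and}\qquad N\leq\OPT(L)\leq2N+Y+2^{n+1}n\sqrt N\ .$$
\end{theorem}

Taking an empty prefix, $n=d$, and $N=M\to\infty$ gives a lower bound of $\frac{d+1}2$ for inputs in which every item has a component above $\frac12$. Such an input has at most $d\cdot\OPT(L)$ items, so Lemma \ref{lem:pool} below shows that this bound is tight for these inputs.

\section{The lower bound for $\boldsymbol{d\geq3}$}\label{sec:lower}
We now use one or two coordinates for very small items. Let $u=\frac1{4M+1}$. By the choice of $\Lambda$, any $4M$ values sum to at most $u$.

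\paragraph{The first part of the input.}
The adversary presents $24M^2$ items. Item $x$ has the component $u$ in coordinate $d$, and $a(x)$ in all other coordinates. Let $X_1$ be the number of bins that $\ALG$ opens for them.

Any $4M$ of these items fit into a bin. Hence this prefix is suitable for $n=d-1$ and $N=3M$. Let $I_1$ be its extension given by Theorem \ref{thm:phases}. Then
$$\ALG(I_1)=X_1+3Md\ .$$

\paragraph{The second part of the input.}
Alternatively, the first part is followed by $8M^2$ items. Item $x$ has the component $u$ in coordinate $d$, the component $4u$ in coordinate $d-1$, and $a(x)$ in all other coordinates. Let $X_2$ be the number of additional bins that $\ALG$ opens.

Any $3M$ items of the first part fit into a bin together with any $M$ items of the second part. Indeed, their sum is $4Mu$ in coordinate $d$, at most $4Mu+u=1$ in coordinate $d-1$, and at most $u$ elsewhere. Hence the two parts form a suitable prefix for $n=d-2$ and $N=4M$. Its extension $I_2$ satisfies
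$$\ALG(I_2)=X_1+X_2+4M(d-1)\ .$$

\paragraph{Proving the resulting lower bound.}
By coordinate $d$, a bin holds at most $4M+1$ items of the two parts. By coordinate $d-1$, a bin opened during the second part holds at most $M$ of them. Thus $(4M+1)X_1+MX_2\geq32M^2$, and therefore
$$4X_1+X_2\geq\frac{128M^2}{4M+1}\geq32M-8\ .$$
Since $\ALG$ is deterministic, $X_1$ is the same for both inputs. We obtain
\begin{equation}\label{eq:sum}
3\cdot\ALG(I_1)+\ALG(I_2)\geq(13d+28)M-8\ .
\end{equation}

Let $R$ be any number larger than the asymptotic competitive ratio of $\ALG$, and let $I\in\{I_1,I_2\}$. As $\OPT(I)\geq3M$, we have $\ALG(I)\leq R\cdot\OPT(I)$ for all sufficiently large $M$. All components in the prefix are at most $4u<\frac1M$, so its large items can be packed $M$ to a bin. There are at most $\ALG(I)$ of them, and thus we may take $Y\leq\ALG(I)/M+1$. Theorem \ref{thm:phases} gives
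$$\left(1-\frac RM\right)\ALG(I)\leq2RN+O(\sqrt M)\ ,$$
where the hidden constants depend only on $d$ and $R$. It follows that $\ALG(I_1)\leq6RM+O(\sqrt M)$ and $\ALG(I_2)\leq8RM+O(\sqrt M)$. Substituting into \eqref{eq:sum} and letting $M$ grow, we find that $26R\geq13d+28$. This proves the next theorem.

\begin{theorem}
For every $d\geq3$, every online algorithm for VP has asymptotic competitive ratio at least $\frac d2+\frac{14}{13}$.
\end{theorem}

\section{The upper bound for all dimensions}\label{sec:upper}
In this section we describe the algorithm and prove \eqref{eq:volume}. Fix an input $L$ and write $\OPT=\OPT(L)$. The {\em volume} $v(x)$ of a vector $x$ is the sum of its components. We identify a bin with the sum of its items. The aim is to reach an average volume of $2$ per bin, apart from $O(\OPT+\log d)$ bins.

\paragraph{The three kinds of items.}
Let $\ell=\lceil\log_2(d+1)\rceil\geq2$. An item is {\em full} if its volume exceeds $1-2^{-\ell}$. An item that is not full is {\em flat} if all its components are at most $\frac34$, and {\em peaked} otherwise.

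A peaked item $x$ has a unique component $x_i>\frac34$, and we again call $i$ its type. As $2^{-\ell}\leq1-x_i<\frac14$, there is a unique $h\in\{2,\ldots,\ell-1\}$ such that
$$2^{-h-1}\leq1-x_i<2^{-h}\ .$$
We call $h$ the {\em class} of $x$. Since $v(x)<1$, the other components of $x$ sum to less than $2^{-h}$.

The algorithm uses separate bins for the flat items, for some selected peaked items of each class, and for a {\em pool}. The pool receives all full items and all peaked items that are not selected.

\paragraph{Packing the pool.}
An item of the pool joins a pool bin that contains exactly one item, if it fits into such a bin. Otherwise it opens a new bin.

\begin{lemma}\label{lem:pool}
If the pool receives $k$ items, it uses at most $(k+\OPT)/2$ bins.
\end{lemma}
\begin{proof}
No two items that end up alone in their bins fit together, so there are at most $\OPT$ such items. Every other bin has two items.
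\end{proof}

\paragraph{Packing the flat items.}
The {\em deficit} of a bin $B$ of flat items is $w(B)=\max\{0,1-v(B)/2\}$. A flat item $x$ joins any such bin $B$ satisfying
\begin{equation}\label{eq:rule}
w(B)>0\qquad\mbox{and}\qquad 8\langle B,x\rangle\leq w(B)\cdot v(x)\ .
\end{equation}
If there is none, it opens a new bin. The rule does not mention the capacity, so we have to prove that it respects it.

\begin{lemma}\label{lem:flat}
The bins of flat items are feasible. If the flat items have total volume $V_{\rm flat}$, then the number of these bins is at most $V_{\rm flat}/2+8\cdot\OPT+1$.
\end{lemma}
\begin{proof}
Fix a bin, and let $Q$ be the sum of $\langle x,y\rangle$ over all unordered pairs of its items. If the bin has volume $t<2$ and receives an item of volume $v<1$, then by \eqref{eq:rule} the quantity $8Q$ increases by at most $(1-t/2)v$. Define $\Phi(t)=\max\{\frac32-t,\,1-\frac t2\}$. We claim that if $t+v<2$, then
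$$(1-t/2)\,v\leq\Phi(t)-\Phi(t+v)\ .$$
For $t\geq1$ the right hand side is $v/2$, and the claim holds. For $t<1$ it is $\min\{v,(1-t+v)/2\}$, and the claim follows from
$$\frac{1-t+v}2-\left(1-\frac t2\right)v=\frac{(1-t)(1-v)}2\geq0\ .$$
The claim applies to all items of the bin except possibly the last one, for which we use $(1-t/2)v\leq\Phi(t)$. The sum telescopes to $8Q\leq\Phi(0)=\frac32$, so $Q\leq\frac3{16}$.

Suppose that the components of the items of the bin in some coordinate sum to more than $1$. Then a subset of these components has a sum $\sigma\in[\frac14,\frac34]$. To find it, take a single component of at least $\frac14$ if there is one, and otherwise add components until their sum first reaches $\frac14$. The remaining components sum to more than $1-\sigma$. Hence $Q>\sigma(1-\sigma)\geq\frac3{16}$, a contradiction.

To count the bins, note that the total deficit increases only when a bin is opened, and then by at most $1$. When an item $x$ opens a bin, every existing bin $B$ has $w(B)v(x)\leq8\langle B,x\rangle$. The total load of the input in each coordinate is at most $\OPT$, so
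$$v(x)\sum_Bw(B)\leq8\Big\langle\sum_BB,\,x\Big\rangle\leq8\cdot\OPT\cdot v(x)\ .$$
Thus the total deficit never exceeds $8\cdot\OPT+1$. The bound follows by summing $1\leq v(B)/2+w(B)$ over all bins.
\end{proof}

\paragraph{Packing the peaked items.}
Two peaked items of class $h$ may have volume slightly below $2$. We compensate for this by packing a fraction $\varepsilon_h=3\cdot2^{-h}<1$ of the class in triples. The selection is done separately for every type: the $q$th item of class $h$ and type $i$ is {\em selected} if $\lceil q\varepsilon_h\rceil>\lceil(q-1)\varepsilon_h\rceil$. Thus exactly $\lceil q\varepsilon_h\rceil$ of the first $q$ such items are selected.

Let $k_h$ be the number of items of class $h$, and let $k'_h$ be the number of selected ones. Then $k'_h\geq\varepsilon_hk_h$. Items of the same type cannot share a bin, so there are at most $\OPT$ of them. Hence the number of selected items of class $h$ and of any one type is at most
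$$K_h=\lceil\varepsilon_h\cdot\OPT\rceil\ .$$
The number $K_h$ is used only in the analysis.

Two items of class $h$ {\em clash} if one of them has a component above $2^{-h-2}$ in the coordinate that is the type of the other. In particular, items of the same type clash. A selected item joins any bin of its class that has at most two items, none of which clashes with it. If there is no such bin, it opens a new one.

\begin{lemma}\label{lem:peaked}
The bins of class $h$ are feasible, and their number is at most $k'_h/3+21K_h/4$.
\end{lemma}
\begin{proof}
In a coordinate that is the type of one of its items, a bin has load at most $1-2^{-h-1}+2\cdot2^{-h-2}=1$. In any other coordinate its load is below $3\cdot2^{-h}<1$.

Suppose that at the end $P$ bins of the class have fewer than three items, and that they contain $U\geq P$ items in total. For any two of these bins, the first item of the later bin clashes with an item of the earlier one. So there are at least $P(P-1)/2$ clashing pairs among the $U$ items.

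On the other hand, at most $U(K_h-1)/2$ of these pairs consist of items of the same type. Apart from its type, an item has at most three coordinates in which its component exceeds $2^{-h-2}$. Hence there are at most $3K_hU$ other clashing pairs. We get $P(P-1)\leq U(7K_h-1)$, and therefore $P^2\leq7K_hU$. The number of bins of the class is
$$\frac{k'_h-U}3+P\ \leq\ \frac{k'_h}3+P-\frac{P^2}{21K_h}\ \leq\ \frac{k'_h}3+\frac{21K_h}4\ ,$$
as claimed.
\end{proof}

\paragraph{Proving the resulting upper bound.}
Let $k_{\rm full}$ and $V_{\rm full}$ be the number and the total volume of the full items. Since $2^\ell-1\geq d$ and $V_{\rm full}\leq d\cdot\OPT$, we have
$$k_{\rm full}\leq V_{\rm full}+\frac{V_{\rm full}}{2^\ell-1}\leq V_{\rm full}+\OPT\ .$$
Let $V_h$ be the total volume of class $h$. Each of its items has volume above $1-2^{-h}$, so
$$\frac{k_h-k'_h}2+\frac{k'_h}3=\frac{k_h}2-\frac{k'_h}6\leq\frac{k_h(1-2^{-h})}2\leq\frac{V_h}2\ .$$
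Moreover,
$$\sum_{h=2}^{\ell-1}K_h\leq\frac32\cdot\OPT+\ell-2\ .$$
The pool receives $k_{\rm full}+\sum_h(k_h-k'_h)$ items. Adding the bounds of Lemmas \ref{lem:pool}, \ref{lem:flat}, and \ref{lem:peaked}, we obtain
$$\ALG(L)\leq\frac{V_{\rm full}+V_{\rm flat}+\sum_hV_h}2+\left(\frac12+\frac12+8+\frac{63}8\right)\OPT+1+\frac{21}4(\ell-2)\ .$$
The coefficient of $\OPT$ is below $17$. Since $\ell\leq\log_2d+1$, the last two terms sum to at most $6\log_2d$. We have proved the following theorem.

\begin{theorem}
For every $d\geq2$, there is a polynomial time online algorithm for VP such that for every input $L$,
$$\ALG(L)\leq\frac{V(L)}2+17\cdot\OPT(L)+6\log_2d\ .$$
Consequently, $\Asym(d)\leq\frac d2+17$ and $\Abs(d)\leq\frac d2+17+6\log_2d$.
\end{theorem}

\begin{thebibliography}{99}
\bibitem{ACFR} Y.~Azar, I.~R. Cohen, A.~Fiat, and A.~Roytman. Packing small vectors. In {\em Proc.\ SODA}, 2016.

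\bibitem{ACKS} Y.~Azar, I.~R. Cohen, S.~Kamara, and F.~B. Shepherd. Tight bounds for online vector bin packing. In {\em Proc.\ STOC}, pages 961--970, 2013.

\bibitem{ACR} Y.~Azar, I.~R. Cohen, and A.~Roytman. Online lower bounds via duality. In {\em Proc.\ SODA}, 2017. arXiv:1604.01697.

\bibitem{BBDEL} J.~Balogh, J.~B\'ek\'esi, G.~D\'osa, L.~Epstein, and A.~Levin. Online bin packing with cardinality constraints resolved. {\em Journal of Computer and System Sciences}, 112:34--49, 2020.

\bibitem{BCEL} J.~Balogh, I.~R. Cohen, L.~Epstein, and A.~Levin. Truly asymptotic lower bounds for online vector bin packing. {\em Mathematical Programming}, 2025. doi:10.1007/s10107-025-02276-3. Conference version in {\em Proc.\ APPROX}, 2021.

\bibitem{BEL} J.~Balogh, L.~Epstein, and A.~Levin. Truly asymptotic lower bounds for online vector bin packing. arXiv:2008.00811, 2020.

\bibitem{BC} N.~Bansal and I.~R. Cohen. An asymptotic lower bound for online vector bin packing. arXiv:2007.15709, 2020.

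\bibitem{Bl} D.~Blackwell. An analog of the minimax theorem for vector payoffs. {\em Pacific Journal of Mathematics}, 6(1):1--8, 1956.

\bibitem{GKW} G.~Galambos, H.~Kellerer, and G.~J. Woeginger. A lower bound for on-line vector-packing algorithms. {\em Acta Cybernetica}, 11(1--2):23--34, 1993.

\bibitem{GGJY} M.~R. Garey, R.~L. Graham, D.~S. Johnson, and A.~C.-C. Yao. Resource constrained scheduling as generalized bin packing. {\em Journal of Combinatorial Theory, Series A}, 21(3):257--298, 1976.

\bibitem{HS} M.~M. Halld\'orsson and M.~Szegedy. Lower bounds for on-line graph coloring. {\em Theoretical Computer Science}, 130(1):163--174, 1994.

\bibitem{LP} Y.~Li and D.~Pankratov. Online vector bin packing and hypergraph coloring illuminated: simpler proofs and new connections. arXiv:2306.11241, 2023.

\bibitem{TE} L.~Tassiulas and A.~Ephremides. Stability properties of constrained queueing systems and scheduling policies for maximum throughput in multihop radio networks. {\em IEEE Transactions on Automatic Control}, 37(12):1936--1948, 1992.
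\end{thebibliography}

\end{document}
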